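\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\X{\mathbb X}
\def\CC{\mathcal C}
\def\FF{\mathcal F}
\def\GG{\mathcal G}
\def\HH{\mathcal H}
\def\LL{\mathcal L}
\def\OO{\mathcal O}
\def\e{\varepsilon}
\def\de{\delta}
\def\la{\lambda}
\def\dd{\,{\rm d}}
\def\dist{\mathsf{dist}}
\def\df{\mathsf{def}}
\def\sgn{\operatorname{sgn}}
\def\one{\mathbf 1}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title{Large deviations of attractive particle systems with arbitrary flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
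We consider one-dimensional attractive lattice gases of misanthrope type in the hyperbolic scaling. We prove a quenched and an annealed large deviation principle for the space-time height profile, with matching bounds at every trajectory. Nothing is assumed about the shape of the flux or about the invariant measures, so that the result covers $K$-exclusion. The rate function charges the shocks that violate Oleinik's condition. For the systems with product invariant measures and nonzero drift we compute it, whether or not the flux is convex. It is the functional of Bellettini, Bertini, Mariani and Novaga, which confirms a conjecture recorded by Bahadoran, Guiol, Ravishankar and Saada.
\end{abstract}

\maketitle

\section{Introduction}

Driven lattice gases are standard models for traffic, molecular transport and surface growth. Their rigorous large-scale theory began in 1981 with Rost's theorem \cite{rost} on the totally asymmetric simple exclusion process (TASEP). Today, it is known for many one-dimensional systems that, when space and time are both rescaled by a factor $N$, the particle density converges to the entropy solution of a conservation law
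\begin{equation}\label{eq:cl}
\partial_t u+\partial_x f(u)=0.
\end{equation}
Results on the large deviations from this limit rely on special features of the exclusion process. Its flux $f$ is a parabola, its invariant measures are explicit, and in the nearest-neighbor case there are exact formulas. All three features may be lost as soon as a site can hold two particles. For general attractive systems, this raises the following questions.
\begin{itemize}
\item[Q1] Does the density satisfy a law of large numbers, whatever the flux and the invariant measures are?
\item[Q2] Does a large deviation principle (LDP) hold in the same generality?
\item[Q3] What is the rate function when the flux is neither convex nor concave?
\end{itemize}

Q1 has been answered. Rezakhanlou \cite{rez} treated product invariant measures, Sepp\"al\"ainen \cite{sep} treated totally asymmetric $K$-exclusion, and Bahadoran, Guiol, Ravishankar and Saada \cite{bgrs06,bgrs10} treated finite-range misanthrope processes with bounded occupation numbers.

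For Q2, the closest earlier work concerns TASEP. Jensen \cite{jensen} and Varadhan \cite{varadhan} showed that the deviations of speed $N$ are weak solutions of \eqref{eq:cl}. They proved an upper bound in terms of the positive part of the production of one entropy, and lower bounds at special solutions; see also \cite{vilensky}. Quastel and Tsai \cite{qt} derived the full LDP for TASEP from a determinantal formula. For the partially asymmetric nearest-neighbor process, exact formulas give a one-point LDP \cite{daszhu}.

Q3 is raised in the introduction of \cite{bgrs10}. For a nonconvex flux, the Jensen--Varadhan functional vanishes at some nonentropic solutions, and \cite{bgrs10} points to a finer functional as the conjectured replacement. That functional was found by Bellettini, Bertini, Mariani and Novaga \cite{bbmn} and by Mariani \cite{mariani} for viscous and stochastic perturbations of \eqref{eq:cl}; see also \cite{bd}. In those models a shock is a smooth layer that passes through each intermediate density. In a lattice gas it may be only a few sites wide, so their argument does not apply. To our knowledge, no hydrodynamic LDP in the hyperbolic scaling was known for a lattice gas with nonconvex flux, or for one without explicit invariant measures.

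In this work, we answer Q2 for the class of \cite{bgrs06}, on the line and on the circle. The rate function is expressed through the flux and the cost $c(a,b)$ of maintaining a single jump from density $a$ to density $b$. In general $c$ is defined by a limit and, like the flux, is not explicit. For the systems with product invariant measures we compute $c$, and we answer Q3 by proving that the rate function is the conjectured one.

Our starting point is the treatment of stochastic gradient descent by Hirsch and Willhalm \cite{hw}, which builds on the weak convergence approach \cite{de}. In their model, one independent data point moves all particles at once. They tilt the data, identify the limit of the tilted system, and pass from a quenched to an annealed LDP. We take as data the Poisson clocks of the graphical construction, cut into unit space-time cells. One datum then updates all configurations at once, and the entropy of a tilt becomes a measure on space-time.

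The lower bound in \cite{hw} rests on uniqueness for a tilted evolution equation. Here no such equation is available, because the relevant tilts live in microscopic strips. We replace uniqueness by a maximum principle between systems that read the same data. This is a local form of the macroscopic stability of Bramson and Mountford \cite{bm}, and we show that it survives every tilt with entropy of order $N$. Two further steps are specific to Q2 and Q3. First, a tilt that maintains a shock at one scale can be repeated so as to maintain it at all larger scales. This gives matching bounds without any knowledge of the invariant measures. Second, a shock whose chord crosses the graph of $f$ can be reduced one lobe at a time, by alternating between attractiveness and time reversal.

Several ingredients come from elsewhere. The local ordering of coupled configurations goes back to \cite{liggett,rez}, and the use of time reversal for a single nonentropic shock goes back to \cite{jensen,varadhan}. Producing a deviation by acting along finitely many curves is in the spirit of \cite{ddv}. Our blow-up argument uses the trace theorems of Vasseur \cite{vasseur} and Panov \cite{panov} and an observation of Preiss \cite{preiss}. Concentration of entropy production on curves is studied in \cite{marconi,amt}, although we do not use these results.

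Section \ref{sec:mod} contains the model and the main results. In Section \ref{sec:over}, we state the key lemmas and deduce both LDPs from them. Section \ref{sec:tight} proves tightness and the maximum principle, and Section \ref{sec:ident} proves the remaining lemmas. The rate function is computed in Section \ref{sec:expl}.

\section{Model and main results}\label{sec:mod}

\subsection{Particle system}
Fix integers $K,R\ge1$, a probability distribution $p$ on $\{\pm1,\dots,\pm R\}$ and a function $\beta\colon\{0,\dots,K\}^2\to[0,1]$. Each site $x$ holds $\eta(x)\in\{0,\dots,K\}$ particles and carries a Poisson clock of rate one. Every ring has two independent marks, a displacement $d\sim p$ and a uniform number in $[0,1]$. If this number is less than $\beta(\eta(x),\eta(x+d))$, one particle moves from $x$ to $x+d$. Throughout, we assume the following.
\begin{itemize}
\item[\textbf{(ATT)}] The function $\beta$ is nondecreasing in its first and nonincreasing in its second argument. Moreover, $\beta(0,\cdot)=\beta(\cdot,K)=0$ and $\beta(1,K-1)>0$.
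\item[\textbf{(IRR)}] For every integer $d\ne0$, either $d$ or $-d$ is a finite sum of elements of the support of $p$.
\end{itemize}
The choice $\beta(i,j)=\one\{i>0,\,j<K\}$ gives $K$-exclusion. The lattice is either $\Z$ or $\Z/N\Z$, and accordingly $\X$ denotes $\R$ or $\R/\Z$. Objects on the circle are lifted periodically when convenient.

The height function is defined by $Y_0(0)=0$, by $Y_t(x)-Y_t(x-1)=\eta_t(x)$, and by letting $Y_t(x)$ decrease (increase) by one when a particle crosses the bond $(x,x+1)$ to the right (left). Fix $T>0$ and put $\Omega:=(0,T)\times\X$. We set $h^N(t,x):=Y_{Nt}(Nx)/N$ for $(Nt,Nx)\in\Z^2$ and interpolate bilinearly. This is a random element of $\CC:=C([0,T]\times\R)$. We equip $\CC$ with a metric $\dist$ for locally uniform convergence that is bounded by the supremum distance.

Put $\Lambda:=\sum_d|d|p(d)$. Let $\LL$ be the set of Lipschitz functions $h\in\CC$ with $0\le\partial_xh\le K$ and $|\partial_th|\le\Lambda$. On the circle, we also require that $h(t,x+1)-h(t,x)$ is constant. The sets $\LL_0:=\{h\in\LL\colon h(0,0)=0\}$ and $\GG:=\{h(0,\cdot)\colon h\in\LL_0\}$ are compact.

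\subsection{Hydrodynamic limit}
We use the following result \cite[Theorem 2.2]{bgrs06}. There is a Lipschitz function $f\colon[0,K]\to[-\Lambda,\Lambda]$ with $f(0)=0$ and the following property. If the empirical measures $N^{-1}\sum_x\eta_0(x)\de_{x/N}$ on $\Z$ converge vaguely to $u_0\dd x$, then those at time $Nt$ converge vaguely in probability to $u(t,\cdot)\dd x$, where $u$ is the entropy solution of \eqref{eq:cl} with datum $u_0$. If a spatially ergodic invariant measure has density $v$, then its mean current is $f(v)$.

We call $h$ a \emph{weak solution} if $\partial_th+f(\partial_xh)=0$ almost everywhere. For such $h$, with $u:=\partial_xh$ and $v\in[0,K]$, define the distribution
$$\varrho_v:=\partial_t(u-v)_++\partial_x\big(\one\{u>v\}(f(u)-f(v))\big).$$
We say that $h$ is \emph{free} in an open set if it is a weak solution there and all $\varrho_v$ are nonpositive there, that is, if $u$ is an entropy solution. Let $(t,x)\mapsto S_tg(x)$ be the free function with initial value $g$. It is the viscosity solution of $\partial_th+f(\partial_xh)=0$, see \cite{kr}. Thus, $S$ is a semigroup and, with $A:=2\Lambda+\mathrm{Lip}(f)+1$,
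\begin{equation}\label{eq:S}
\min_{|y-x|\le At}(g-g')(y)\le S_tg(x)-S_tg'(x)\le\max_{|y-x|\le At}(g-g')(y).
\end{equation}
The \emph{cone} with apex $z=(t,x)$ and height $r$ is
$$C(z,r):=\{(t',x')\colon t-r\le t'\le t,\ |x'-x|\le A(t-t')\},$$
and its \emph{base} is its section at time $t-r$. On the circle we only use heights $r\le1/(20A)$. The \emph{defect} of $h$ on this cone is
$$\df_h(z,r):=\big|h(z)-\big(S_rh(t-r,\cdot)\big)(x)\big|.$$
By Kruzhkov's local uniqueness theorem \cite[Chapter 6]{daf}, $h$ is free in an open set if and only if its defect vanishes on all cones in that set.

\subsection{Large deviations}
For $a\ne b$ in $[0,K]$, let $\ell_{a,b}$ be the affine function that agrees with $f$ at $a$ and $b$, and let $s$ be its slope. A \emph{front of type $(a,b)$} is a function
$$W(t,x)=\psi(x-st)-\ell_{a,b}(0)\,t,$$
where $\psi$ is Lipschitz and $\psi(0)=0$. We require that, on the negative half-line, $\psi'$ takes values in the connected component of $\{f=\ell_{a,b}\}$ containing $a$, and on the positive half-line in the component containing $b$. We call $s$ the speed of the front. A front is a weak solution and is free off the line $x=st$. Let $W_{a,b}$ be the front with $\psi'=a$ on the left and $\psi'=b$ on the right. If $f$ is affine on no interval, there are no other fronts.

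For the process on $\Z$ with $T=1$ and $Y_0=\lfloor W_{a,b}(0,\cdot)\rfloor$, put
\begin{equation}\label{eq:c}
c(a,b):=\lim_{\de\downarrow0}\liminf_{N\to\infty}-\frac1N\log\P\big(\dist(h^N,W_{a,b})<\de\big)\in[0,\infty],
\end{equation}
and let $c(a,a):=0$. Theorem \ref{thm:quenched} below shows that the upper limit gives the same value.

A \emph{blow-up} of $h$ at $z\in\Omega$ is a locally uniform limit of $r^{-1}(h(z+r\,\cdot)-h(z))$ along some sequence $r\to0$. A \emph{path} is the graph $\Gamma$ of an $A$-Lipschitz map $\gamma\colon[0,T]\to\X$. The \emph{density} of a finite measure $\la$ along $\Gamma$ is the derivative of $t\mapsto\la(\Gamma\cap([0,t]\times\X))$, which exists almost everywhere. We say that a finite measure $\la$ on $\Omega$ is \emph{admissible} for $h\in\LL$ if the following two conditions hold.
\begin{itemize}
\item[(A1)] For every $\e>0$ there is $C_\e<\infty$ such that $\df_h(z,r)\le\e r+C_\e\la(C(z,r))$ for all cones in $\Omega$.
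\item[(A2)] For every path and almost every $t$, the density of $\la$ at $t$ is at least $c(a,b)$ whenever a front of type $(a,b)$ and speed $\gamma'(t)$ is a blow-up of $h$ at $(t,\gamma(t))$.
\end{itemize}
With $\inf\emptyset=\infty$, the dynamical rate function is
$$I(h):=\inf\{\la(\Omega)\colon\la\text{ is admissible for }h\}.$$
Condition (A1) is unchanged when $\la$ is multiplied by a positive constant. So it is a regularity requirement on $h$, while (A2) sets the price. All LDPs below have speed $N$.

\begin{theorem}[Annealed LDP for $h^N$]\label{thm:annealed}
Assume \textbf{(ATT)} and \textbf{(IRR)}. Suppose that the initial configurations are independent of the clocks and that $h^N(0,\cdot)$ satisfies the LDP in $\GG$ with rate function $I_0$. Then $h^N$ satisfies the LDP in $\CC$ with the good rate function that equals $I_0(h(0,\cdot))+I(h)$ on $\LL_0$ and $\infty$ elsewhere.
\end{theorem}

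The LDP for the particle density follows by contraction. To compute $I$, we use the condition of Cocozza-Thivent \cite{coc} for product invariant measures.
\begin{itemize}
\item[\textbf{(PROD)}] The drift $m:=\sum_dd\,p(d)$ is nonzero, $\beta(i,j)-\beta(j,i)=\beta(i,0)-\beta(j,0)$ for all $i,j$, and there is a positive probability vector $(w_0,\dots,w_K)$ such that
$$w_iw_j\beta(i,j)=w_{i-1}w_{j+1}\beta(j+1,i-1),\qquad i>0,\ j<K.$$
\end{itemize}
Let $e(v):=\sup_\mu\big(\mu v-\log\sum_iw_i\exp(\mu i)\big)$ be the static entropy. Write $\|\varrho_v^+\|$ for the supremum of $\varrho_v(\varphi)$ over all $\varphi\in C_c^\infty(\Omega)$ with $0\le\varphi\le1$. The functional of \cite{bbmn}, with the weight given by the Einstein relation, is
$$\HH(h):=\int_0^K\|\varrho_v^+\|\,e''(v)\dd v$$
if $h$ is a weak solution, and $\HH(h):=\infty$ otherwise.

\begin{theorem}[Explicit rate function]\label{thm:explicit}
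Assume \textbf{(ATT)}, \textbf{(IRR)} and \textbf{(PROD)}. Then $I=\HH$ on $\LL$, and
\begin{equation}\label{eq:cexpl}
c(a,b)=\int_{a\wedge b}^{a\vee b}\big[\sgn(a-b)\big(f(v)-\ell_{a,b}(v)\big)\big]_+\,e''(v)\dd v.
\end{equation}
\end{theorem}

If the chord does not cross the graph of $f$, then \eqref{eq:cexpl} is the Jensen--Varadhan cost. Crossings occur already for $K=2$. For instance, take $p(1)=1$, $\beta(1,0)=\beta(2,1)=1/2$, $\beta(2,0)=1$ and $\beta(1,1)=\alpha^2\le1/2$ with $\alpha>0$. Then \textbf{(PROD)} holds with $w$ proportional to $(\alpha,1,\alpha)$. We have $f(1)=\alpha/(1+2\alpha)$, while $f(1/2)=f(3/2)\to1/8$ as $\alpha\to0$. So $f$ has two humps for small $\alpha$.

Without \textbf{(PROD)}, the rate function has the following form.

\begin{corollary}[Form of the rate function]\label{cor:form}
Assume \textbf{(ATT)} and \textbf{(IRR)}, and let $h\in\LL$.
\begin{enumerate}
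\item[(i)] If $I(h)<\infty$, then $h$ is a weak solution.
\item[(ii)] We have $I(h)=0$ if and only if $h$ is free in $\Omega$. In particular, $c(a,b)=0$ if and only if Oleinik's condition $\sgn(a-b)(f-\ell_{a,b})\le0$ holds between $a$ and $b$.
\item[(iii)] If $h$ is a weak solution and $u=\partial_xh$ has finite total variation on $\Omega$, then
$$I(h)=\int_0^T\sum_{x\in\X}c\big(u(t,x-),u(t,x+)\big)\dd t.$$
\end{enumerate}
\end{corollary}

All these statements are derived from the LDP for deterministic initial configurations.

\begin{theorem}[Quenched LDP for $h^N$]\label{thm:quenched}
Assume \textbf{(ATT)} and \textbf{(IRR)}. If the initial configurations are deterministic and $h^N(0,\cdot)\to g_0\in\GG$, then $h^N$ satisfies the LDP in $\CC$ with the good rate function that equals $I(h)$ if $h\in\LL_0$ and $h(0,\cdot)=g_0$, and $\infty$ otherwise.
\end{theorem}

\section{Proof overview}\label{sec:over}

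\subsection{Proof of Theorem \ref{thm:quenched} -- Quenched LDP}
As in \cite{hw}, we represent the entropy of a tilt through conditional laws of the data, prove tightness, and identify the limits. The letters $C$ and $\kappa$ denote positive constants that do not depend on $N$.

\subsubsection{Representation formula}
For a site $x$ and an integer $k\ge0$, let $X_{k,x}$ record the rings at $x$ during $(k,k+1]$, with their marks. We call $(k,x)$ a \emph{cell} in \emph{layer} $k$, and $X_{k,x}$ its \emph{datum}. The data are independent with a common law $\pi$.

Let $\Q$ be another law for the initial configuration and the data in the layers $k\le NT$. Let $\P$ have the same initial distribution and independent $\pi$-distributed data. We order the cells layer by layer, and write $\pi_{k,x}$ for the conditional law under $\Q$ of $X_{k,x}$ given the initial configuration and the earlier cells. The $\sigma$-algebra $\FF_k$ is generated by the initial configuration and the layers below $k$. Relative entropy is denoted by $H(\cdot\mid\cdot)$.

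\begin{proposition}[Localized representation]\label{prop:rep}
Let $\la^N$ give mass $N^{-1}\E_\Q[H(\pi_{k,x}\mid\pi)]$ to the cell $(k,x)$. Its total mass is $H(\Q\mid\P)/N$. For every $k$ and every finite set $B$ of cells in layers at least $k$,
\begin{equation}\label{eq:rep}
\E_\Q\big[H\big(\mathsf{Law}_\Q(X_B\mid\FF_k)\bigm|\pi^{\otimes B}\big)\big]\le N\la^N(B).
\end{equation}
\end{proposition}

\begin{proof}
The first claim is the chain rule for relative entropy \cite{de}. For the second, apply the chain rule within $B$. The law of a datum given $\FF_k$ and the earlier cells of $B$ is a conditional average of its law given all earlier cells. The claim follows because $H(\cdot\mid\pi)$ is convex.
\end{proof}

A \emph{tilt} is a sequence of such laws $\Q_N$, indexed by an infinite set of $N$, with $H(\Q_N\mid\P)=O(N)$. We place the cell $(k,x)$ at the point $(k/N,x/N)$. A tilt \emph{has cost} $\la$ if \eqref{eq:rep} holds for some measures $\la^N$ that converge vaguely to $\la$. By Proposition \ref{prop:rep}, every tilt has a subsequence whose cost has mass at most $\liminf H(\Q_N\mid\P)/N$. We use the entropy inequality
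\begin{equation}\label{eq:ent}
\Q(E)\log\big(1+1/\P(E)\big)\le H(\Q\mid\P)+\log2
\end{equation}
in two ways. First, events of probability at most $\exp(-\kappa N^2)$ have vanishing probability under every tilt. Second, $\Q_N(E_N)\to1$ implies $\liminf N^{-1}\log\P(E_N)\ge-\limsup H(\Q_N\mid\P)/N$.

We often \emph{copy} data into a new system. This system starts at some layer $k_0$ from a deterministic or $\FF_{k_0}$-measurable configuration. It reads the old data in a chosen set of cells and fresh independent $\pi$-samples in all others. By convexity, \eqref{eq:rep} holds for the new system with $\la^N$ restricted to the copied cells.

Two tilts on one probability space are \emph{coupled on} an open set $\OO$ if they read the same data in $N\OO$ and the following holds. Their joint law has relative entropy $O(N)$ with respect to a law under which the common data are independent $\pi$-samples, each layer being independent of the past of both systems. Copying produces couplings of this kind.

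\subsubsection{Tightness}

\begin{lemma}[Superexponential tightness]\label{lem:tight}
For every $\de>0$ there is $\kappa>0$ such that $\sup_\eta\P_\eta(\dist(h^N,\LL_0)>\de)\le\exp(-\kappa N^2)$ for large $N$.
\end{lemma}

Hence, under any tilt, $h^N$ converges in distribution along subsequences to random elements of $\LL$. We call these the \emph{limits} of the tilt.

A continuous function satisfies the \emph{maximum principle} in an open set $\OO$ if, on each cone in $\OO$, its value at the apex lies between its minimum and its maximum over the base. Equivalently, the value at the apex is also taken on the base. Iterating over small cones shows that this property is local. It is preserved by locally uniform limits and extends by continuity to cones whose interior lies in $\OO$. By \eqref{eq:S}, it holds for the difference of two free functions.

\begin{lemma}[Maximum principle under tilts]\label{lem:mp}
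If two tilts are coupled on $\OO$ and $(h,h')$ is a joint limit, then almost surely $h-h'$ satisfies the maximum principle in $\OO$.
\end{lemma}

\subsubsection{Identification -- upper bound}
We show that the cost of a tilt is admissible for its limit. The first lemma gives (A1).

\begin{lemma}[Defects require entropy]\label{lem:defect}
There are constants $C_\e$, depending only on the model and on $\e>0$, such that every limit $h$ of a tilt with cost $\la$ satisfies
$$\E[\df_h(z,r)]\le\e r+C_\e\la(C(z,r))$$
for all cones in $[0,T]\times\X$. In particular, $h$ is almost surely free off the support of $\la$.
\end{lemma}

\begin{lemma}[Blow-ups along paths]\label{lem:blow}
Let $\la$ be a finite measure on $\Omega$ with density $\theta$ along the graph of a path $\gamma$. For almost every $t$, the following holds with $z:=(t,\gamma(t))$ and $s:=\gamma'(t)$.
\begin{enumerate}
\item[(i)] As $r\to0$, the measures $r^{-1}\la(z+r\,\cdot)$ converge vaguely to the measure $\theta(t)\dd t'$ on the line $x'=st'$.
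\item[(ii)] If $h\in\LL$ and $\la$ satisfy \textup{(A1)}, then some blow-up of $h$ at $z$ is free in $\R^2$ or is a front of speed $s$.
\end{enumerate}
\end{lemma}

We say that a pair $(a,b)$ with speed $s$ is \emph{sustainable at price} $\theta$ if for every $\tau>0$ there is a tilt on $\Z$, defined for \emph{all} large $N$, with the following properties. It starts from $\lfloor W_{a,b}(0,\cdot)\rfloor$, its entropy is at most $N(\theta\tau+o(1))$, and its limit on $[0,\tau]\times\R$ is $W_{a,b}$. Moreover, outside a neighborhood of width $o(N)$ of the segment $\{(t,st)\colon0\le t\le N\tau\}$, its data are fresh $\pi$-samples.

\begin{lemma}[From one scale to all scales]\label{lem:scale}
\leavevmode
\begin{enumerate}
\item[(i)] Let a tilt have cost $\la$ and a deterministic limit $h$. Suppose that a front of type $(a,b)$ is a blow-up of $h$ at $z\in\Omega$, and that $r^{-1}\la(z+r\,\cdot)$ converges vaguely to $\theta\dd t$ on the line of this front. Then $(a,b)$ is sustainable at price $\theta$, and $c(a,b)\le\theta$.
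\item[(ii)] If $c(a,b)<\infty$, then $(a,b)$ is sustainable at price $c(a,b)$. If $W_{a',b'}$ is a front of type $(a,b)$, then $c(a',b')=c(a,b)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:quenched} -- upper bound]
We claim that for every $h\in\LL_0$,
\begin{equation}\label{eq:U}
\lim_{\de\downarrow0}\limsup_{N\to\infty}\sup_\eta\frac1N\log\P_\eta\big(\dist(h^N,h)<\de\big)\le-I(h).
\end{equation}
Suppose that the left-hand side equals $-\alpha>-\infty$. Along a subsequence, we find initial configurations and $\de_N\to0$ such that the events $\{\dist(h^N,h)<\de_N\}$ have probability at least $\exp(-N\alpha-o(N))$. Conditioning on them gives a tilt with limit $h$. Along a further subsequence, it has a cost $\la$ of mass at most $\alpha$. The restriction of $\la$ to $\Omega$ satisfies (A1) by Lemma \ref{lem:defect}, and (A2) by Lemmas \ref{lem:blow}(i) and \ref{lem:scale}(i). Hence $I(h)\le\alpha$.

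Given a closed set $F$, cover the compact set $F\cap\LL_0$ by finitely many open balls that are small enough for \eqref{eq:U} to hold up to a prescribed error. For centers with $h(0,\cdot)\ne g_0$, choose balls that $h^N$ eventually avoids. The rest of $F$ has positive distance from $\LL_0$ and is negligible by Lemma \ref{lem:tight}.
\end{proof}

\subsubsection{Identification -- lower bound}
A \emph{plan} is a finite family of disjoint closed line segments $\sigma_k\subseteq[0,T]\times\X$, each labeled by a pair $(a_k,b_k)$ whose speed is that of $\sigma_k$. Its \emph{price} is $\sum_kc(a_k,b_k)|\sigma_k|$, where $|\sigma_k|$ is the duration of $\sigma_k$. A function $g\in\LL$ \emph{follows} the plan if it is free in $\Omega\setminus\bigcup_k\sigma_k$ and if $g-W_{a_k,b_k}(\cdot-z)$ satisfies the maximum principle near every point $z\in\sigma_k$ other than the endpoints. The next lemma takes the place of the uniqueness assumption in \cite{hw}.

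\begin{lemma}[Finitely many shocks determine the profile]\label{lem:plan}
Let $\la$ be admissible for $h\in\LL$, and let $\e>0$. There is a plan of price at most $\la(\Omega)+\e$ such that every $g\in\LL$ that follows it and has $g(0,\cdot)=h(0,\cdot)$ satisfies $\sup|g-h|\le\e$.
\end{lemma}

\begin{lemma}[Realization of plans]\label{lem:real}
For every plan of price $\alpha<\infty$ and every sequence of deterministic initial configurations, there is a tilt with entropy at most $N(\alpha+o(1))$ whose limits almost surely follow the plan.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:quenched} -- lower bound]
Let $h\in\LL_0$ with $I(h)<\infty$, and let $0<\e<\de$. Suppose that $h^N(0,\cdot)\to h(0,\cdot)$ along some infinite set of $N$. Choose an admissible $\la$ of mass at most $I(h)+\e$. Lemmas \ref{lem:plan} and \ref{lem:real} give a tilt with entropy at most $N(I(h)+2\e+o(1))$ under which $\dist(h^N,h)<\de$ with probability tending to one. Applying \eqref{eq:ent} and letting $\e\to0$ yields
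\begin{equation}\label{eq:L}
\liminf_{N}\frac1N\log\P\big(\dist(h^N,h)<\de\big)\ge-I(h),
\end{equation}
which is the lower bound.
\end{proof}

\subsubsection{Identification -- good rate function}
Let $h_k\to h$ in $\LL_0$. Every ball around $h$ contains a ball around $h_k$ for large $k$. By \eqref{eq:L}, the left-hand side of \eqref{eq:U} is therefore at least $-\liminf_kI(h_k)$. Thus, $I$ is lower semicontinuous on the compact set $\LL_0$, also when the initial profile varies. This completes the proof of Theorem \ref{thm:quenched}.

\subsection{Proof of Theorem \ref{thm:annealed} -- Annealed LDP}
Fix $h\in\LL_0$ and condition on the initial configuration. By \eqref{eq:U} and the upper bound for $h^N(0,\cdot)$,
$$\lim_{\de\downarrow0}\limsup_N\frac1N\log\P\big(\dist(h^N,h)<\de\big)\le-I_0(h(0,\cdot))-I(h).$$
The covering argument above extends this to closed sets. Next, let $\de,\e>0$. Then \eqref{eq:L} holds up to $\e$, uniformly over the initial profiles in some neighborhood of $h(0,\cdot)$, since otherwise a diagonal sequence would violate \eqref{eq:L}. Multiplying by the probability of this neighborhood gives the lower bound. The rate function is lower semicontinuous and infinite off $\LL_0$, so it is good. \qed

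\section{Proof of tightness and of the maximum principle}\label{sec:tight}

\begin{proof}[Proof of Lemma \ref{lem:tight}]
Fix a small $\e>0$ and $M>0$, and put $L:=\lceil\e N\rceil$. The average of $Y$ over $x+1,\dots,x+L$ differs from $Y(x)$ by at most $KL$. A ring with displacement $d$ changes the sum over these sites by at most $|d|$, and only rings at $L+2R$ sites contribute. Between integer times $k<k'\le NT+1$, the sum of $|d|$ over these rings is a compound Poisson variable with bounded jumps and mean $\Lambda(L+2R)(k'-k)$. It exceeds its mean by $\e LN$ with probability at most $\exp(-\kappa N^2)$. We take a union bound over the $O(N^3)$ choices of $k$, $k'$ and $x$. Outside an event of probability $\exp(-\kappa N^2)$, with a smaller $\kappa$, we get
$$|h^N(t,x)-h^N(t',x)|\le\Lambda|t-t'|+C\e,\qquad t,t'\in[0,T],\ |x|\le M.$$
The spatial slopes of $h^N$ lie in $[0,K]$. By the Arzel\`a--Ascoli argument, any sequence of functions satisfying these bounds with $\e\to0$ and $M\to\infty$ has a limit point in $\LL_0$. Thus, for suitable $\e$ and $M$, the bounds imply $\dist(h^N,\LL_0)\le\de$.
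\end{proof}

If jumps have range larger than one, the dynamics need not preserve the order of height functions. We therefore use a Lyapunov function.

\begin{proof}[Proof of Lemma \ref{lem:mp}]
By locality, we may assume that $\OO$ is a small open rectangle. Write $\xi:=\eta-\eta'$. We say that there is a \emph{conflict} at $x$ if $\xi$ takes both signs on $[x-R,x+R]$.

\emph{Step 1: one ring.} A ring at $x$ with displacement $d$ changes $Y-Y'$ only if exactly one of the two systems jumps. Suppose that it is the first. By \textbf{(ATT)}, we then have $\xi(x)>0$ or $\xi(x+d)<0$. The ring lowers $\xi(x)$ and raises $\xi(x+d)$ by one, and it changes $Y-Y'$ by one at $|d|$ sites. Hence, $|\xi(x)|+|\xi(x+d)|$ does not increase. If it decreases, we speak of an \emph{annihilation}. If there is no conflict at $x$, then $\xi$ keeps its sign on $[x-R,x+R]$, and one unit of $|\xi|$ moves between $x$ and $x+d$. The case of the second system is symmetric.

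\emph{Step 2: conflicts are rare.} Let $\OO'\subseteq\OO$ be a closed rectangle. We claim that under the tilted law,
\begin{equation}\label{eq:conf}
\E\int\frac1N\sum_x\one\{(t,x/N)\in\OO',\ \text{conflict at $x$ at time $Nt$}\}\dd t\longrightarrow0.
\end{equation}
Suppose that there is a conflict at $x$. By \textbf{(IRR)}, two sites where $\xi$ has opposite signs are the ends of a chain of distinct sites whose steps lie in the support of $p$. The length of the chain is bounded by a constant. A ring along the chain with uniform mark below $\beta(1,K-1)$ moves a particle whenever its source is nonempty and its target is not full. A bounded number of such rings therefore packs the particles of both systems at the end of the chain. The two configurations are then ordered on the chain, so an annihilation has occurred. Thus, there are constants $L_1,\kappa_0>0$ and an event of conditional probability at least $\kappa_0$ that forces an annihilation and depends only on the rings within distance $L_1$ of $x$ during the next unit of time.

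Fix $\sigma\in[0,1)$ and a residue class modulo $2L_1+1$. Let $Z$ count the conflicts in $N\OO'$ at times in $\sigma+\Z$ and sites in this class. The corresponding events use disjoint sets of rings. By Azuma's inequality, under the untilted law they force at least $\kappa_0Z-\e N^2$ annihilations, except with probability $\exp(-\kappa N^2)$. On the other hand, the number of annihilations in a slightly larger rectangle is at most $CN$ plus the number of rings within distance $R$ of its vertical sides. This is at most $\e N^2$, except with probability $\exp(-\kappa N^2)$. By \eqref{eq:ent}, the tilted expectation of $Z$ is $o(N^2)$, uniformly in $\sigma$. Summing over the classes and integrating over $\sigma$ gives \eqref{eq:conf}.

\emph{Step 3: the Lyapunov function.} Fix a cone in $\OO$ with apex $(t_0,x_0)$ and base at time $t_1$, a level $M\in\R$, and a small $\rho>0$. Let $\chi$ be smooth and nonincreasing, equal to one on $(-\infty,\rho]$ and to zero on $[2\rho,\infty)$. For $t\in[t_1,t_0]$, the weight
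$$\omega(t,x):=\exp(-At)\,\chi\big(|x-x_0|-A(t_0-t)\big)$$
is smooth, is supported in $\OO$, and satisfies $\partial_t\omega=-A(\omega+|\partial_x\omega|)$. Let $\phi$ be smooth, bounded and nondecreasing, with bounded derivatives, and positive exactly on $(M,\infty)$. At time $Nt$, put $\Delta:=(Y-Y')/N$ and
$$G(x):=N|\phi(\Delta(x))-\phi(\Delta(x-1))|,\qquad\Phi_t:=\frac1N\sum_x\omega(t,x/N)\big(\phi(\Delta(x))+G(x)\big).$$

Consider a ring at $x$ with displacement $d$ that changes $\Delta$. Below, $\omega$ and $\partial_x\omega$ without arguments are evaluated at $(t,x/N)$, and $\phi'$ at $\Delta(x)$. For $|y-x|\le R$, we have $G(y)=\phi'|\xi(y)|+O(1/N)$ both before and after the ring. By Step 1, before the ring $\phi'\le G(x)+G(x+d)+O(1/N)$.

The sum $\sum_y\omega(t,y/N)\phi(\Delta(y))$ increases by at most $|d|\,\omega\phi'/N+O(N^{-2})$. If there is no conflict at $x$, then $\sum_{|y-x|\le R}G(y)$ telescopes and is unchanged, while $\sum_{|y-x|\le R}(y-x)|\xi(y)|$ changes by at most $|d|$. Expanding the weight to first order, we see that $\sum_y\omega(t,y/N)G(y)$ increases by at most $|d|\,|\partial_x\omega|\phi'/N+O(N^{-2})$. If there is a conflict, this sum increases by at most $C/N$, because $\sum_{|y-x|\le R}|\xi(y)|$ does not increase. Altogether, the ring increases $\Phi$ by at most $N^{-2}$ times
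$$|d|\,(\omega+|\partial_x\omega|)\big(G(x)+G(x+d)\big)+C\,\one\{\text{conflict at }x\}+C/N.$$

This expression is bounded and predictable, and only rings in a space-time region of volume $O(N^2)$ contribute. By the exponential martingale inequality, its sum over these rings differs from its compensator by more than $\e N^2$ with untilted probability at most $\exp(-\kappa N^2)$. By \eqref{eq:ent} and \eqref{eq:conf}, the jumps of $\Phi$ thus add up to at most
$$2\Lambda\int_{t_1}^{t_0}\frac1N\sum_x(\omega+|\partial_x\omega|)(t,x/N)\,G(x)\dd t+o(1)$$
in tilted probability. Since $A\ge2\Lambda$, the decrease of $\omega$ in time compensates the integral. Hence, $\Phi_{t_0}\le\Phi_{t_1}+o(1)$.

We pass to the limit, using the Skorokhod representation. On the event that $h-h'<M$ on the closed $2\rho$-neighborhood of the base at time $t_1$, we have $\Phi_{t_1}=0$ for large $N$. On this event, $\int\omega\,\phi(h-h')\dd x=0$ at time $t_0$, so $(h-h')(t_0,x_0)\le M$. Finally, we take countable dense families of cones, levels and $\rho$, and exchange the two systems.
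\end{proof}

\section{Proofs for Theorem \ref{thm:quenched} -- quenched LDP}\label{sec:ident}

\subsection{Proofs -- upper bound}
We first turn the hydrodynamic limit into an exponential estimate. Height functions are interpolated linearly in space.

\begin{proof}[Proof of Lemma \ref{lem:defect}]
\emph{Step 1: one block.} For the untilted system on $\Z$ and an integer $n$, put
$$U_{i,j}:=\frac1n\sup_{jn\le x\le(j+1)n}\big|Y_{in}(x)-S_nY_{(i-1)n}(x)\big|.$$
We claim that $U_{1,0}\to0$ in probability as $n\to\infty$, uniformly in the initial configuration. By compactness of $\GG$, it suffices to consider a sequence of configurations whose profiles at scale $n$ converge. By Lemma \ref{lem:mp} and \eqref{eq:S}, we may delete all particles outside $[-(A+2)n,(A+2)n]$. Up to a constant, the height function is then the distribution function of the particles. The entropy solution conserves mass, so the vague convergence in the hydrodynamic limit gives uniform convergence of these distribution functions. Since $f(0)=0$, the limit is given by $S_1$. This proves the claim.

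Moreover, $U_{1,0}\le C+Z/n$, where $Z$ counts the rings up to time $n$ that could move a particle across the bond $(0,1)$. This variable is Poisson with mean $\Lambda n$. Hence, $\sup_\eta\E_\eta[\exp(\alpha U_{1,0})]\to1$ for every $\alpha>0$.

\emph{Step 2: many blocks.} Let $U^*_{k,j}$ be the maximum of $\sum_{i\le k}U_{i,j_i}$ over all sequences with $j_k=j$ and $|j_i-j_{i-1}|\le A+1$. By \eqref{eq:S} and induction on $k$,
$$|Y_{kn}(x)-S_{kn}Y_0(x)|\le nU^*_{k,j},\qquad jn\le x\le(j+1)n.$$
There are at most $(2A+3)^k$ such sequences. Given $\e>0$, put $\alpha:=\e^{-1}\log(4A+6)$. For all large $n$, Step 1 bounds the conditional expectation of $\exp(\alpha U_{i,j})$ given the past at time $(i-1)n$ by two. Therefore,
\begin{equation}\label{eq:lpp}
\E[\exp(\alpha U^*_{k,j})]\le(4A+6)^k=\exp(\alpha\e k).
\end{equation}

\emph{Step 3: localization.} Let $z=(t,x)$ and let $\OO$ be a small bounded neighborhood of $C(z,r)$. From the layer $k_0:=\lfloor N(t-r)\rfloor$ on, copy the data in $N\OO$ into a system on $\Z$ started from $Y_{k_0}$. By Lemma \ref{lem:mp}, the limits of the two systems agree at $z$. By \eqref{eq:rep}, the conditional entropy of the new data given the starting configuration is at most $N\la(\overline\OO)+o(N)$. Fix $n$ as in Step 2 and put $k:=\lfloor Nr/n\rfloor$. The variational formula for relative entropy and \eqref{eq:lpp} give, for the new system,
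$$\alpha\,\E_{\Q_N}[U^*_{k,j}]\le\alpha\e k+N\la(\overline\OO)+o(N).$$
Multiply by $n/(\alpha N)$, let $N\to\infty$ using Fatou's lemma, and shrink $\OO$. This proves the lemma with $C_\e=n/\alpha$.
\end{proof}

For the next proof, we need Panov's trace theorem \cite{panov}. Let $F$ be continuous, and let $u$ be a bounded entropy solution of $\partial_tu+\partial_yF(u)=0$ on one side of a segment of the line $y=0$. Then, for each $v$, the function
$$q_v(u):=\sgn(u-v)\big(F(u)-F(v)\big)$$
has a limit in $L^1_{\rm loc}({\rm d}t)$ as $y\to0$ outside a null set. No nondegeneracy of $F$ is required.

\begin{proof}[Proof of Lemma \ref{lem:blow}]
(i) Let $\Gamma$ be the graph of $\gamma$. For the restriction of $\la$ to $\Gamma$, the claim holds wherever $\gamma$ is differentiable and the density exists. The rest of $\la$ does not charge $\Gamma$. It therefore gives mass $o(r)$ to the ball of radius $r$ around almost every point of $\Gamma$, see \cite[Theorem 2.56]{afp}.

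(ii) The set of blow-ups at $z$ is compact and invariant under dilations. Following \cite{preiss}, we show that for almost every $t$ it is also invariant under translations along the line $x'=st'$. Extend $h$ to a Lipschitz function on $\R^2$, and let $\Theta(t,r)$ be its rescaling by $r$ around $(t,\gamma(t))$. These functions lie in a compact metric space. For $\mathcal U$ in a countable base of this space and $k\ge1$, consider the closed set
$$E_{\mathcal U,k}:=\{t\colon\Theta(t,r)\notin\mathcal U\text{ for all }r<1/k\}.$$
We discard the null set of times that lie in some $E_{\mathcal U,k}$ without being a density point of it. Let $\Theta(t,r_n)\to V$, and put $V^\tau:=V((\tau,s\tau)+\cdot)-V(\tau,s\tau)$. If $V^\tau$ were not a blow-up at $z$, then $t\in E_{\mathcal U,k}$ for some $\mathcal U\ni V^\tau$ and some $k$. We could then choose $t_n\in E_{\mathcal U,k}$ with $t_n=t+\tau r_n+o(r_n)$. But $\Theta(t_n,r_n)\to V^\tau$, a contradiction. Consequently, a blow-up of $V$ at any point of the line is a blow-up of $h$ at $z$.

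Now, fix a blow-up $V$. By (A1) and (i), it is free off the line. In the coordinate $y=x'-st'$, its slope $u$ is thus an entropy solution on both sides of $y=0$ for the flux $F(v):=f(v)-sv$. Let $q_v^\pm$ be the traces of $q_v(u)$. For each $M$, the quantities
$$r^{-2}\int_{|t'-\tau|<Mr}\int_{0<\pm y<Mr}\big|q_v(u(t',y))-q_v^\pm(\tau)\big|\dd y\dd t'$$
tend to zero in $L^1_{\rm loc}({\rm d}\tau)$ as $r\to0$. Along some sequence $r_n\to0$, they therefore tend to zero for almost every $\tau$, all integers $M$ and all rational $v\in[0,K]$.

Fix such a $\tau$, and let $P^\pm$ be the set of $a\in[0,K]$ with $q_v(a)=q^\pm_v(\tau)$ for all these $v$. The sets $P^\pm$ are nonempty and compact, and on the respective side the distance of the rescaled slopes from $P^\pm$ tends to zero locally in measure. If $a<a'$ lie in $P^+$, then the choice $v=0$ gives $F(a)=F(a')$, and the choices $v\in(a,a')$ show that $F$ is constant on $[a,a']$. So $P^+$ lies in one component of a level set $\{F=j^+\}$, and likewise $P^-$ in one component of a level set $\{F=j^-\}$.

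Let $W$ be a blow-up of $V$ at $(\tau,s\tau)$ along a subsequence of $r_n$. On each side, its slope lies in the corresponding component, and $(\partial_t+s\partial_x)W=-j^\pm$. Continuity on the line forces $j^+=j^-$. If the two components coincide, then $W$ is free in $\R^2$. Otherwise, $W$ is a front of speed $s$.
\end{proof}

The next proof is where we dispense with the invariant measures.

\begin{proof}[Proof of Lemma \ref{lem:scale}]
(i) Let $s$ be the speed of the given front. We modify the front in the region $|x-st|>5A$, giving it slope $a$ on the left and $b$ on the right. The result is a front $W$ of the same type. It agrees with the given one on $\Pi:=[0,1]\times[-4A,4A]$, and $W-W_{a,b}$ is bounded.

\emph{Step 1: extracting a block.} Shift $z$ to the origin, and let $r$ run through the sequence that defines the blow-up. Put $W^r:=rW(\cdot/r)$. Copy the data in $\lfloor rN\rfloor\Pi$ into a system on $\Z$ with deterministic initial profiles converging to $W^r(0,\cdot)$. Let $g^r$ be a limit of this system, and let $0<t\le r$.

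If $|x|\le2Ar$, then the cone $C((t,x),t)$ lies in $r\Pi$. Since $h-h(z)-W^r=o(r)$ on $r\Pi$, Lemma \ref{lem:mp} gives $|g^r-W^r|(t,x)=o(r)$. If $|x|\ge2Ar$, then the cone lies in $\{|x'|\ge Ar\}$. There, $W^r$ is free and the copied cost is $o(r)$. So Lemma \ref{lem:defect} gives $\E|g^r-W^r|(t,x)=o(r)$.

The total copied cost is $r\theta+o(r)$. By a diagonal choice of $N$, and with $n:=\lfloor rN\rfloor$, we obtain a tilt along a sequence $n\to\infty$ whose limit on $[0,1]\times\R$ is $W$. Its data outside $n\Pi$ are fresh, and the law $\nu_n$ of its data in $n\Pi$ has relative entropy at most $n(\theta+o(1))$.

\emph{Step 2: one block with arbitrary input.} Let a system $Y$ on $\Z$ start from any height function and read these data. Let $\hat Y$ start from the same height function, with the data in $n\Pi$ replaced by fresh ones. Then $\hat Y$ is untilted. Put $W^n:=nW(\cdot/n)$ and fix an integer $M>4A+R(2R+1)$.

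For $|x|\le Mn$, we compare $Y$ with the system of Step 1. By Lemma \ref{lem:mp} and compactness of $\GG$,
\begin{equation}\label{eq:near}
|Y_n(x)-W^n(n,x)|\le\max_{|x'-x|\le An}|Y_0(x')-W^n(0,x')|+n\Xi',
\end{equation}
where $\Xi'\ge0$ does not depend on $x$ and tends to zero in probability, uniformly in $Y_0$. Let $Z$ count the rings up to time $n$ that could move a particle across the bond at $Mn$ or the bond at $-Mn$. These rings are untilted, so $Z$ is Poisson with mean $2\Lambda n$. The spatial Lipschitz bound allows us to take $\Xi'\le C+Z/n$. Hence $\E[\Xi']\to0$, uniformly in $Y_0$.

Next, put $\Xi'':=n^{-1}\sup_{|x|\ge Mn}|Y_n(x)-\hat Y_n(x)|$. Start a marker at $\lceil4An\rceil+2R$, and move it by $R$ to the right at each ring within distance $R$ of it. It jumps at rate $2R+1$, and the two systems agree to its right. With a second marker on the left, this shows that $\Xi''=0$ with probability tending to one. In any case, $n\Xi''$ is at most the sum of $|\eta_n-\hat\eta_n|$ beyond the two bonds. By Step 1 of the proof of Lemma \ref{lem:mp}, this sum is at most $Z$. Hence, $\E[\Xi'']\to0$, uniformly in $Y_0$.

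For $|x|\ge Mn$, we have $W^n(n,x)=S_nW^n(0,\cdot)(x)$. Let $U_{1,j}$ be the block defects of $\hat Y$ from the proof of Lemma \ref{lem:defect}. Combining \eqref{eq:S} and \eqref{eq:near}, we obtain for every $j$ and all $x\in[jn,(j+1)n]$ that
\begin{equation}\label{eq:rec}
|Y_n(x)-W^n(n,x)|\le\max_{|x'-x|\le An}|Y_0(x')-W^n(0,x')|+n\big(U_{1,j}+\Xi'+\Xi''\big).
\end{equation}

\emph{Step 3: repetition.} Start from $\lfloor W_{a,b}(0,\cdot)\rfloor$, which is within $Cn$ of $W^n(0,\cdot)$. For $0\le i<\lceil\tau N/n\rceil$, put independent samples of $\nu_n$ into the boxes $(in,\lfloor isn\rfloor)+n\Pi$, and use fresh data elsewhere. Up to a constant, $W^n$ is invariant under translations along its line. So \eqref{eq:rec} applies in each time interval of length $n$, with a rounding error $O(1)$. In each interval we use a new auxiliary system $\hat Y$. Given the past, it is untilted, so \eqref{eq:lpp} holds for its block defects. By Jensen's inequality, $\E[U^*_{k,j}]\le\e k$ once $n$ is large. Iterating \eqref{eq:rec} gives
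$$\sup_x\E\big|Y_{kn}(x)-W_{a,b}(kn,x)\big|\le Cn+kn\,\e_n,\qquad k\le\lceil\tau N/n\rceil,$$
where $\e_n\to0$ does not depend on $k$ or $N$. Now, let $n=n(N)$ tend to infinity along the sequence of Step 1, so slowly that $n/N\to0$. The entropy is at most $N(\theta\tau+o(1))$, and by Lemma \ref{lem:tight} the pointwise convergence to $W_{a,b}$ is locally uniform. Thus, $(a,b)$ is sustainable at price $\theta$. With $\tau=1$, \eqref{eq:ent} gives $c(a,b)\le\theta$.

(ii) Suppose that $c(a',b')<\infty$ and that $W_{a',b'}$ is a front of type $(a,b)$. Conditioning on the events in \eqref{eq:c}, along a subsequence and with $\de\to0$, gives a tilt with limit $W_{a',b'}$ and a cost of mass at most $c(a',b')$. The density of this cost along the line of the front is at most $c(a',b')$ on a set of times of positive measure. By Lemma \ref{lem:blow}(i), part (i) applies at one of these times. So $(a,b)$ is sustainable at price $c(a',b')$, and $c(a,b)\le c(a',b')$. The choice $(a',b')=(a,b)$ gives the first claim. The second follows because the roles of the two pairs can be exchanged.
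\end{proof}

\subsection{Proofs -- lower bound}

\begin{proof}[Proof of Lemma \ref{lem:plan}]
Fix $\de>0$. We use the diamonds
$$D(z,r):=\{(t',x')\colon|t'-t|+|x'-x|/A\le r\}\subseteq\Omega,\qquad z=(t,x),\ r\le1/(20A).$$
A diamond is the intersection of a backward and a forward cone, so a path meets it during a single time interval. On the circle, the bound on $r$ prevents a return after winding.

\emph{Step 1: choice of the plan.} Call $D=D(z,r)$ \emph{good} if $\la(\partial D)=0$ and there is a function $W$ with
$$\sup_D|h-h(z)-W(\cdot-z)|\le\de\la(D)$$
that is of one of two kinds. Either $W$ is free in $\R^2$, or $W$ is a front of a type $(a,b)$ with $c(a,b)|\sigma|\le(1+\de)\la(D)$. Here, $\sigma$ is the intersection of $D$ with the line of $W(\cdot-z)$. Let $E$ be the set of points that are centers of arbitrarily small good diamonds.

We claim that $\la$-almost every point of a path $\Gamma$ lies in $E$. Decompose the restriction of $\la$ to $\Gamma$ with respect to ${\rm d}t$. At almost every point for the singular part, $\la(D(z,r))/r\to\infty$, and we can take $W=0$. At almost every point for the absolutely continuous part, the density is positive, and we take the blow-up from Lemma \ref{lem:blow}(ii). The two inequalities then follow from Lemma \ref{lem:blow}(i) and (A2). In both cases, a slight change of the radii ensures $\la(\partial D)=0$.

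Diamonds are balls for a norm. By the Vitali--Besicovitch theorem \cite[2.8.9 and 2.8.18]{federer}, there are disjoint good diamonds $D_1,\dots,D_n$ that cover $E$ up to outer $\la$-measure $\de$. Therefore,
\begin{equation}\label{eq:cover}
\la\Big(\Gamma\setminus\bigcup_k\operatorname{int}D_k\Big)\le\de\qquad\text{for every path }\Gamma.
\end{equation}
Let $W_k$ be the translated function that approximates $h$ on $D_k$. The segments $\sigma_k$ of the diamonds of the second kind form a plan of price at most $(1+\de)\la(\Omega)$.

\emph{Step 2: comparison in a diamond.} Let $g$ follow this plan. We claim that $g-W_k$ satisfies the maximum principle near each point of $D_k$ other than an endpoint of $\sigma_k$. Off the segment, both functions are free. Near an inner point of the segment, replace the slope of $W_k$ by $a_k$ and $b_k$ in strips of width $\rho$ to the left and right of the segment. The new front is a translate of $W_{a_k,b_k}$ near the segment and is free off it. By locality, its difference with $g$ satisfies the maximum principle on a neighborhood that does not depend on $\rho$. Letting $\rho\to0$ proves the claim.

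\emph{Step 3: tracing the error backwards.} Fix $z_0=(t_0,x_0)$ with $t_0>0$, a small $\rho>0$, and a step size $\tau$ that divides $t_0$. We choose points $z_j$ at the times $t_0-j\tau$ recursively, with $z_{j+1}$ on the base of $C_j:=C(z_j,\tau)$. A step is \emph{exceptional} if $z_j$ is within distance $\rho$ of an endpoint of a segment or of the times $0$ and $T$. By compactness, the following choices are possible once $\tau$ is small compared with $\rho$.
\begin{itemize}
\item In an exceptional step, take $z_{j+1}$ directly below $z_j$. Then $g-h$ and all $g-W_k$ change by at most $2\Lambda\tau$.
\item Otherwise, if $z_j\in D_k$, use Step 2 to choose $z_{j+1}$ with the same value of $g-W_k$.
\item In the remaining steps, $C_j$ meets no segment, so $g$ is free near $C_j$. Let $z_{j+1}$ maximize $|g-h|$ on the base. By \eqref{eq:S} and (A1), for every $\e'>0$,
$$|g-h|(z_j)\le|g-h|(z_{j+1})+\e'\tau+C_{\e'}\la(C_j).$$
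\end{itemize}
The points $z_j$ lie on a path, so the indices with $z_j\in D_k$ are consecutive. Over these steps, $g-h$ changes by at most $2\de\la(D_k)+C\tau$ plus the contribution of the exceptional steps. Since $g=h$ at time zero,
$$|g-h|(z_0)\le2\de\la(\Omega)+\e'T+C_{\e'}{\sum_j}'\la(C_j)+C(n+1)(\rho+\tau),$$
where the sum runs over the steps of the third kind.

Let $\tau\to0$ along a sequence for which the paths converge uniformly to a path $\Gamma$. Each point lies in at most two cones $C_j$. The cones in the sum eventually lie in any given neighborhood of the compact set $(\Gamma\setminus\bigcup_k\operatorname{int}D_k)\cap\{\rho\le t\le T-\rho\}$. By \eqref{eq:cover}, the upper limit of the sum is at most $2\de$. Letting $\rho\to0$, we obtain
$$\sup|g-h|\le2\de\la(\Omega)+\e'T+2\de C_{\e'}.$$
It remains to choose first $\e'$ and then $\de$ small enough.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:real}]
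By Lemma \ref{lem:scale}(ii), each pair $(a_k,b_k)$ is sustainable at price $c(a_k,b_k)$. Take the corresponding tilts with durations $|\sigma_k|$, independent of each other, and translate them onto the segments. Choose disjoint thin tubes around the segments, each over the time interval of its segment. Copy the data of the $k$th tilt into the $k$th tube, and use fresh data elsewhere. The entropy is at most $N(\alpha+o(1))$. The cost from Proposition \ref{prop:rep} is supported on the segments, so every limit is free off them by Lemma \ref{lem:defect}. Lemma \ref{lem:mp} gives the maximum principle inside the tubes.
\end{proof}

\section{Proofs of Theorem \ref{thm:explicit} and Corollary \ref{cor:form}}\label{sec:expl}

We begin with the corollary, since the proof of the theorem uses it. Adding a constant to $h$ does not change $I(h)$.

\begin{proof}[Proof of Corollary \ref{cor:form}]
(i) Let $\la$ be admissible. At Lebesgue-almost every point $z$, the function $h$ is differentiable and $\la(C(z,r))=o(r)$. By (A1), its linearization at $z$ has zero defect, which means that $\partial_th+f(\partial_xh)=0$ at $z$.

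(ii) If $I(h)=0$, then the left-hand side of \eqref{eq:U} is zero by \eqref{eq:L}. The proof of \eqref{eq:U} then shows that the zero measure is admissible, so $h$ is free. Conversely, if $h$ is free, then by Lemma \ref{lem:defect} the untilted process with this initial profile converges to $h$. So $I(h)=0$ by \eqref{eq:U}. Finally, \eqref{eq:U} and \eqref{eq:L} give $c(a,b)=I(W_{a,b})$ for $\X=\R$ and $T=1$, and $W_{a,b}$ is free exactly under Oleinik's condition.

(iii) The measure $|Du|$ satisfies (A1). Otherwise, there would be $\e>0$ and cones $C_n$ of heights $r_n$ with defect larger than $\e r_n+n|Du|(C_n)$. Since the defect is at most $2\Lambda r_n$, we get $|Du|(C_n)=o(r_n)$. After rescaling to a unit cone, Poincar\'e's inequality shows that a subsequence converges to a linear weak solution. Its defect is zero, a contradiction.

By the structure theorem for functions of bounded variation \cite[Theorem 3.78]{afp}, outside a set of zero length, the blow-up of $h$ is unique. It is linear off the jump set of $u$, and equals $W_{u^-,u^+}$ on the jump set, where $u^\pm$ are the traces. By the Rankine--Hugoniot condition, jumps have speed less than $A$. So countably many paths cover the jump set up to zero length, and at almost every common point they have the speed of the jump. Let $\la_c$ be the measure $c(u^-,u^+)\dd t$ on the jump set. By (A2), every admissible measure dominates $\la_c$.

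Conversely, suppose that $\la_c$ is finite. If a linear function is a front of type $(a,b)$, then $W_{a,b}$ is free and $c(a,b)=0$. Together with Lemma \ref{lem:scale}(ii), this shows that $\la_c$ satisfies (A2). Hence, $\la_c+\de|Du|$ is admissible for every $\de>0$.
\end{proof}

We need three lemmas on the cost $c$ and one on the functional $\HH$. The first two do not use \textbf{(PROD)}.

\begin{lemma}[Profiles that follow a plan]\label{lem:follow}
For every $g_0\in\GG$ and every plan of price $\alpha<\infty$, some $g\in\LL_0$ with $g(0,\cdot)=g_0$ follows the plan and has $I(g)\le\alpha$.
\end{lemma}

\begin{proof}
Let $g$ be a limit of the tilt from Lemma \ref{lem:real}. For a bounded continuous function $G$ on $\CC$,
$$\E_{\Q_N}[G(h^N)]\le\frac1NH(\Q_N\mid\P)+\frac1N\log\E[\exp(NG(h^N))].$$
If $G\le I$ on $\LL_0$, then Theorem \ref{thm:quenched} and Varadhan's lemma give $\E[G(g)]\le\alpha$. Since $I$ is lower semicontinuous, monotone approximation yields $\E[I(g)]\le\alpha$. So some realization of $g$ has the required properties.
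\end{proof}

\begin{lemma}[Densities on a common chord]\label{lem:chord}
If $v$ lies strictly between $a$ and $b$ and $f(v)=\ell_{a,b}(v)$, then
$$c(a,v)\vee c(v,b)\le c(a,b)\le c(a,v)+c(v,b).$$
\end{lemma}

\begin{proof}
We work with $\X=\R$ and $T=1$. Consider the weak solution with two parallel jumps at distance $\de$, from $a$ to $v$ and from $v$ to $b$. By Corollary \ref{cor:form}(iii), its rate is $c(a,v)+c(v,b)$. It converges to $W:=W_{a,b}$ as $\de\to0$, so lower semicontinuity gives the second inequality.

For the first, assume that $c(a,b)<\infty$, and let $W'$ be $W_{a,v}$ or $W_{v,b}$. We treat $a>b$. In this case $W'$ is the minimum of two linear weak solutions, and $W\le W'$ with equality on the common line of the two fronts. For $a<b$, the minimum becomes a maximum and all inequalities between profiles are reversed.

Let $\tau=1/k$ and $g(0,\cdot):=W'(0,\cdot)$. We construct $g$ on successive time intervals of length $\tau$. If $g\ge W'$ on the line at the start of an interval, we continue $g$ as a free function. Otherwise, we use Lemma \ref{lem:follow} to continue it with rate at most $\tau c(a,b)$, following the plan that consists of this piece of the line with label $(a,b)$. The sum of admissible measures for the pieces is admissible for $g$. Indeed, by \eqref{eq:S}, the defect on a cone is at most the sum over the intervals of the largest defect on its subcones in that interval. Thus, $I(g)\le c(a,b)$.

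Let $M=C\tau$ bound the variation of $g-W'$ along the line during one interval. We show by induction that $|g-W'|\le M$ everywhere. Off the line, $g-W'$ satisfies the maximum principle. So it suffices to prove the bound on the line during the current interval.

In an interval of the first kind, $g-W'\ge-M$ on the line by the choice of $M$. Moreover, $g\le W'+M$, by \eqref{eq:S} applied to each of the two linear solutions. In an interval of the second kind, $g-W'\le M$ on the line by the choice of $M$. The function $g-W$ satisfies the maximum principle on the whole strip, and at the start of the interval it is at least $g-W'\ge-M$. So $g-W'=g-W\ge-M$ on the line.

Hence, $g\to W'$ as $\tau\to0$, and lower semicontinuity gives $I(W')\le c(a,b)$.
\end{proof}

From now on, we assume \textbf{(PROD)}. Consider the product measure on the circle with marginal proportional to $w_i\exp(\mu i)$. By the second identity in \textbf{(PROD)}, the reversed jump rates with respect to this measure are those of the system with kernel $p(-\,\cdot)$. By the first identity, the two systems leave each configuration at the same total rate. So the measure is invariant, and time reversal amounts to a spatial reflection.

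These product measures are also invariant on $\Z$, see \cite{coc}. Thus, $f(v)$ is $m$ times the expectation of $\beta(\eta(0),\eta(1))$ under the one with density $v$. Both $v$ and $f(v)$ are rational functions of $\exp(\mu)$. Since all $w_i$ are positive, it follows that $f$ is real analytic on $[0,K]$. It vanishes at the endpoints and nowhere else. Therefore, $f$ meets every affine function at only finitely many points. Also, $1/e''(v)$ is the variance of the marginal with mean $v$, so $e''\ge4/K^2$ and $e''(v)\le C/(v(K-v))$.

For a jump from $a$ to $b$, the distribution $\varrho_v$ has density
\begin{equation}\label{eq:jump}
\sgn(a-b)\big(f(v)-\ell_{a,b}(v)\big)\,\one\{a\wedge b<v<a\vee b\}
\end{equation}
with respect to ${\rm d}t$ along the jump.

\begin{lemma}[Time reversal]\label{lem:rev}
For $a\ne b$, we have $c(a,b)=c(b,a)+\int_b^a(f-\ell_{a,b})\,e''\dd v$.
\end{lemma}

\begin{proof}
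Start the process on the circle from the product measure with marginal $w$. By Mogulskii's theorem \cite[Theorem 5.1.2]{dz}, Theorem \ref{thm:annealed} applies with $I_0(g)=\int_0^1e(g')\dd x$. Put $\hat h(t,x):=h(T,0)-h(T-t,-x)$. If $T$ is rational and $NT$ is an integer, then $\hat h^N$ has the same law as $h^N$. By uniqueness of the rate function,
$$\int_0^1e(\partial_xh(0,x))\dd x+I(h)=\int_0^1e(\partial_xh(T,x))\dd x+I(\hat h),\qquad h\in\LL_0.$$
Take an initial density that jumps from $a$ to $b$ at one point, is constant near this point on either side, and is smooth elsewhere. For small $T$, there is a weak solution $h$ that keeps this jump and is classical away from it. By Corollary \ref{cor:form}(iii), $I(h)=Tc(a,b)$ and $I(\hat h)=Tc(b,a)$. The integral $\int_0^1(u-v)_+\dd x$ changes at the rate \eqref{eq:jump}. By conservation of mass, so does $\int_0^1(v-u)_+\dd x$. We integrate against $e''(v)\dd v$, using the first expression for $v>K/2$ and the second for $v<K/2$. This shows that $\int_0^1e(u)\dd x$ changes at the rate $\int_b^a(f-\ell_{a,b})e''\dd v$.
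\end{proof}

For an open set $\OO$, let $\HH_\OO$ be defined as $\HH$, but with test functions supported in $\OO$. The following lemma is standard; compare \cite{bbmn}.

\begin{lemma}[Lower semicontinuity of $\HH$]\label{lem:lsc}
If functions $h_n$ with slopes in $[0,K]$ converge to $h$ locally uniformly in $\OO$, then $\HH_\OO(h)\le\liminf_n\HH_\OO(h_n)$.
\end{lemma}

\begin{proof}
We may assume that $\HH_\OO(h_n)$ is bounded. Testing against a cutoff function shows that the total variation of $\varrho_v$ on a compact set is at most $2\|\varrho_v^+\|+C$. The production of a $C^2$ entropy $\zeta$ is $\int\zeta''(v)\varrho_v\dd v$. Since $e''$ is bounded below, these productions are locally bounded as measures. They are also bounded in $W^{-1,\infty}$, and hence precompact in $H^{-1}_{\rm loc}$ by Murat's lemma. As $f$ is affine on no interval, Tartar's theorem gives $\partial_xh_n\to\partial_xh$ in $L^1_{\rm loc}$; see \cite{tartar} or \cite[Chapter 17]{daf}. So $h$ is a weak solution, and each $\varrho_v$ converges as a distribution. The claim follows from the definition of $\|\varrho_v^+\|$ as a supremum and from Fatou's lemma.
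\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
\emph{Step 1: the cost of a jump.} Let $\bar c(a,b)$ denote the right-hand side of \eqref{eq:cexpl}. It satisfies the identity of Lemma \ref{lem:rev} as well. Hence,
\begin{equation}\label{eq:swap}
c(a,b)=\bar c(a,b)\quad\text{if and only if}\quad c(b,a)=\bar c(b,a).
\end{equation}
We argue by induction on the number of zeros of $f-\ell_{a,b}$ strictly between $a$ and $b$. If there is none, then $(a,b)$ or $(b,a)$ satisfies Oleinik's condition. For that pair, both $c$ and $\bar c$ vanish, and \eqref{eq:swap} settles the other.

Otherwise, let $v$ be the zero closest to $a$. Then $(a,v)$ or $(v,a)$ satisfies Oleinik's condition. In the first case $c(a,v)=\bar c(a,v)=0$, so Lemma \ref{lem:chord} and the induction hypothesis give
$$c(a,b)=c(v,b)=\bar c(v,b)=\bar c(a,b).$$
In the second case $c(v,a)=\bar c(v,a)=0$, and in the same way
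$$c(b,a)=c(b,v)=\bar c(b,v)=\bar c(b,a).$$
By \eqref{eq:swap}, this proves \eqref{eq:cexpl}.

\emph{Step 2: $I\le\HH$.} Let $\HH(h)<\infty$. Then $\varrho_v$ is a Radon measure for almost every $v$, and $\la:=\int\varrho_v^+e''(v)\dd v$ has mass $\HH(h)$. Suppose that (A1) fails. As in the proof of Corollary \ref{cor:form}(iii), we find cones of heights $r_n$ with defect at least $\e r_n$ and $\la$-mass $o(r_n)$. Rescale to a unit cone and pass to a convergent subsequence. By Lemma \ref{lem:lsc}, the limit is a weak solution with $\varrho_v\le0$ in the interior of the cone for almost every $v$, and by continuity for every $v$. So its defect is zero, a contradiction.

For (A2), take a point of a path where Lemma \ref{lem:blow}(i) holds with density $\theta$, and suppose that $W_{a,b}$ is a blow-up there. Apply Lemma \ref{lem:lsc} to the rescalings of $h$ on $\OO:=(0,1)\times(-2A,2A)$. By \eqref{eq:jump} and Step 1, we get $c(a,b)=\HH_\OO(W_{a,b})\le\theta$. Thus, $\la$ is admissible.

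\emph{Step 3: $\HH\le I$.} First, let $g\in\LL$ be free off finitely many disjoint segments $\sigma_k$. Since $f$ is affine on no interval, the sets $P^\pm$ in the proof of Lemma \ref{lem:blow} are single points, and the functions $q_v$ separate points. So $\partial_xg$ has strong traces $u^\pm$ on the segments. At almost every point with $u^-\ne u^+$, that proof shows that $W_{u^-,u^+}$ is a blow-up of $g$ and has the speed of the segment. Cutting off test functions near the segments shows that $\varrho_v$ is at most the measure on the segments with density \eqref{eq:jump}, evaluated at $(u^-,u^+)$. By Step 1 and (A2),
$$\HH(g)\le\sum_k\int_{\sigma_k}c(u^-,u^+)\dd t\le I(g).$$

Now, let $h\in\LL_0$ with $I(h)<\infty$. By Lemmas \ref{lem:plan} and \ref{lem:follow}, there are functions $g_n$ of this kind that converge uniformly to $h$ and satisfy $I(g_n)\le I(h)+1/n$. Lemma \ref{lem:lsc} yields $\HH(h)\le\liminf_n\HH(g_n)\le I(h)$.
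\end{proof}

\end{document}
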